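\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HP}{\mathsf{H}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\N}{\mathrm{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\mfr}{\mathfrak{r}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Limits of Fundamental Geodesics]{Weak-$*$ Limits of Fundamental Geodesics in Arithmetic Hyperbolic Manifolds}
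\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which invariant measures of the geodesic flow, on the modular surface or on a Bianchi orbifold, are limits of single closed geodesics of fundamental discriminant. Every invariant probability measure is such a limit after multiplication by $2/3$. It is a limit with no loss of mass if its entropy is at least $6/7$ of the maximum, and $1/3$ of the maximum suffices for symmetric measures. On the Picard manifold, symmetry only means that orientation is ignored. Above these thresholds, compactly supported measures are limits of low-lying geodesics. Assuming the $abc$ conjecture, every invariant probability measure is a limit. The proofs use entropy, expander graphs, and the square sieve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Limits of Closed Geodesics}\

By Duke's theorem \cite{duke}, the closed geodesics of a large fundamental discriminant, taken together, are nearly uniform on the modular surface. Single closed geodesics of unrestricted discriminant behave in the opposite way: their arc length measures are dense among all invariant probability measures \cite{sigmund,CS}. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} asked whether any of this freedom survives for fundamental discriminants, and specifically whether one compact set can hold infinitely many fundamental geodesics. Bourgain and Kontorovich showed that it can \cite{BK2}, even for reciprocal geodesics \cite{BK3}. McKeon \cite{mckeon} treated the Picard manifold, and presented the question as a case of a more basic one: which measures occur as weak-$*$ limits?

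The sieves in those papers need a family of geodesics whose entropy is extremely close to the maximum, and the resulting theorems do not identify a limit measure. Guan, Wu and Wu \cite{GWW} recently proved that periodic measures on the modular surface stay dense under local conditions on the quadratic field, but they do not control the conductor.

In this paper we prescribe the limit and find fundamental geodesics which converge to it.

\subsection{The Main Theorems}\

Let $F$ be $\mathbb{Q}$ or an imaginary quadratic field, $\OO$ its ring of integers, and $n=[F:\mathbb{Q}]$. The group $\Gamma=\SL(\OO)$ acts on the upper half space $\mathbb{H}=\mathbb{H}^{n+1}$, and the geodesic flow acts on
$$
\XX=\Gamma\backslash T^1\mathbb{H}.
$$
The modular surface is the case $\OO=\mathbb{Z}$ and the Picard manifold is the case $\OO=\mathbb{Z}[i]$. An invariant probability measure $\mu$ has entropy $h(\mu)\in[0,n]$, and the Liouville measure $m_\XX$ has entropy $n$.

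The oriented axis of a loxodromic $\gamma\in\Gamma$ projects to a closed geodesic, with invariant probability measure $\mu_\gamma$. The geodesic is \emph{fundamental} if $F[\gamma]\cap M_2(\OO)$ is the maximal order of the field $F[\gamma]$. For $\mathbb{Z}$ and $\mathbb{Z}[i]$ this says that the associated primitive quadratic form has fundamental discriminant.

Call a measure a \emph{fundamental limit} if each of its neighborhoods, in the weak-$*$ topology defined by $C_c(\XX)$, contains $\mu_\gamma$ for infinitely many fundamental geodesics. Call it a \emph{low-lying limit} if this remains true when the geodesics are confined to a suitable fixed compact set.

The isometry $\sigma$ of $\mathbb{H}$ extending $z\mapsto -z$ normalizes $\Gamma$. Let $\iota$ be the involution of $\XX$ which applies $\sigma$ and then reverses direction. A measure is \emph{symmetric} if $\iota$ preserves it. On the modular surface $\iota$ sends the geodesic of an ideal class to that of the inverse class. On the Picard manifold $\sigma$ is induced by an element of $\Gamma$, so $\iota$ is time reversal.

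\begin{theorem}\label{main}
Let $\mu$ be an invariant probability measure on $\XX$, and suppose that either
\begin{enumerate}
\item[(i)] $\mu$ is symmetric and $h(\mu)\geq n/3$, or
\item[(ii)] $h(\mu)\geq 6n/7$.
\end{enumerate}
Then $\mu$ is a fundamental limit.

Suppose further that the inequality is strict. Then for every neighborhood $\mathcal V$ of $\mu$, the number of fundamental geodesics of length at most $X$ with $\mu_\gamma\in\mathcal V$ is at least $e^{(h(\mu)/2-o(1))X}$ in case \textup{(i)} and at least $e^{(h(\mu)-o(1))X}$ in case \textup{(ii)}. If also $\mu$ has compact support, it is a low-lying limit.
\end{theorem}

On the Picard manifold, a measure and its symmetrization have the same entropy and the same projection to $\Gamma\backslash\mathbb{H}^3$. So the projection of \emph{every} invariant measure of entropy at least $2/3$, out of a possible $2$, is a limit of fundamental geodesics. The area measure of a finite-area totally geodesic surface is an example.

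The next theorem assumes nothing about the entropy of $\mu$.

\begin{theorem}\label{any}
Let $\mu$ be any invariant probability measure on $\XX$.
\begin{enumerate}
\item[(a)] For $0\le\rho\le 2/3$, the measure $\rho\mu$ is a fundamental limit.
\item[(b)] For $1/6<\theta\le1$ there is $\eta=\eta(\theta)>0$ with the following property. If $\mu$ and $\mu'$ are symmetric invariant probability measures and $h(\mu')>n-\eta$, then $(1-\theta)\mu+\theta\mu'$ is a fundamental limit. It is a low-lying limit if $\mu$ and $\mu'$ have compact support.
\end{enumerate}
\end{theorem}

By (a), every invariant probability measure occurs up to normalization. The set of fundamental limits is closed, so by (b) it contains $\frac56\mu+\frac16m_\XX$ for every symmetric $\mu$. Thus fundamental geodesics on the Picard manifold can concentrate five sixths of their length along any given closed geodesic.

We are not able to treat all measures without loss of mass unconditionally. Measures of small entropy lead to square-free values in arbitrarily sparse sets, as does the conjecture of Erd\H{o}s, Mauduit and S\'ark\"ozy on integers with digits $0$ and $1$ (see \cite{bazlov}). We do get the complete answer conditionally.

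\begin{theorem}\label{abc}
Assume the $abc$ conjecture for $F$. Then every invariant probability measure on $\XX$ is a fundamental limit, and every symmetric one with compact support is a low-lying limit.
\end{theorem}

\subsection{Strategy of the Proof}\

\subsubsection{From a Measure to a Random Word}\

As in Katok's construction of horseshoes \cite{katok}, we convert $\mu$ into a finite alphabet of matrices whose geodesic segments are typical for $\mu$. Between consecutive letters we insert a random element of a fixed set built from generators of $\Gamma$. The product $W$ is then typical for $\mu$, and Selberg's theorem makes it equidistribute modulo every ideal. Extracting expansion from short subwords in this way is an idea of Bourgain, Kontorovich and Magee \cite{BKM}, also used in \cite{mckeon}.

\subsubsection{Factoring the Discriminant}\

Suppose that the entries of $W$ have norm at most $T$. No value of $W$ has probability above $T^{-2\delta}$, where $\delta$ is about $h(\mu)/n$. For a symmetric measure we follow $W=\mat abcd$ by its mirror image. This produces an ambiguous form, in the sense of Gauss (see \cite{sarnakrec}), of discriminant $4abcd$. It is then enough to make the four entries square-free.

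\subsubsection{Beyond Expansion}\

Expansion removes the squares of primes up to a tiny power of $T$. To go further we cut $W$ into two long pieces and a short middle. Two independent copies of a long piece agree projectively modulo $\mfq$ only if $\mfq$ divides a determinant, and a nonzero determinant has few divisors. On average over $\mfq$ this is just short of equidistribution, and any spectral gap for the middle piece makes up the difference. We obtain a level of distribution $T^{\delta-\epsilon}$.

If an entry factors as $\mfm\mfp^2$, then $\mfp$ or $\mfm$ has norm at most $T^{1/3}$. For $\delta>1/3$ we treat the first case directly and the second with Heath-Brown's square sieve \cite{HB}. For Theorem~\ref{any} a short part of the word ranges over a dense set, and a lattice argument reaches the same level with half as much entropy.

\section{Closed Geodesics and Quadratic Orders}

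We write $\N$ for the norm of an element or an ideal, so that $\N z=|z|^n$. A prime is \emph{odd} if it does not divide $2$. A vector is \emph{unimodular} if its coordinates generate $\OO$. Two unimodular vectors give the same point of $\PP(\OO/\mfq)$ exactly when $\mfq$ divides their determinant. Put $\psi(\mfq)=|\PP(\OO/\mfq)|\ge\N\mfq$.

The following standard facts are used without comment. The map $\Gamma\to\SL(\OO/\mfq)$ is onto. A nonzero $z\in\OO$ has $O_\epsilon((\N z)^\epsilon)$ ideal divisors. An ideal $\mfa$ contains $O(Y/\N\mfa)$ nonzero elements of norm at most $Y$, and a coset of $\mfa$ contains $C_FY/\N\mfa+O(1+(Y/\N\mfa)^{1/2})$ elements of norm at most $Y$. All constants may depend on $F$.

For $g=\mat abcd$ put $g^*=\mat dbca$. On $\Gamma$ we have $g^*=\sigma g^{-1}\sigma$, so $(gg')^*=g'^*g^*$. Say that $g$ is \emph{admissible at $\mfp$} if $\mfp^2$ divides none of its entries and, in case $\mfp\mid2$, the prime $\mfp$ divides exactly one entry. Say that $g$ is \emph{admissible} if this holds at every $\mfp$.

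\begin{lemma}\label{criterion}
A loxodromic $\gamma\in\Gamma$ gives a fundamental geodesic if $\tr^2\gamma-4$ is square-free, or if $\gamma=gg^*$ with $g\in\Gamma$ admissible.
\end{lemma}
\begin{proof}
In the first case $\OO[\gamma]$ has square-free discriminant and is maximal. In the second,
$$
gg^*=(ad+bc)I+2\xi,\qquad \xi=\mat0{ab}{cd}0,
$$
so $F[\gamma]=F[\xi]$. Localize at $\mfp$, with uniformizer $\varpi$. Since $a,b$ are coprime and square-free, $ab$ has valuation $0$ or $1$, and so does $cd$. If both valuations are $1$, replace $\xi$ by $\xi/\varpi$. Now $\xi$ is an integral matrix and $\xi^2$ is a scalar of valuation $0$ or $1$. If the valuation is $1$, the minimal polynomial of $\xi$ is Eisenstein. If it is $0$, then $\mfp$ is odd by admissibility, and the polynomial has unit discriminant. Either way $\OO_\mfp[\xi]$ is maximal.
\end{proof}

\section{A Symbolic Encoding of Geodesics}

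\subsection{A Contracting Semigroup}\

In the Riemann sphere let
$$
\HP=\{\operatorname{Re}z\ge0\}\cup\{\infty\},\qquad \DD=\{|z-2|\le3/2\},
$$
and define
$$
\GG=\{g\in\Gamma: g\HP\subset\DD,\ g^*\HP\subset\DD\}.
$$
This is a semigroup, closed under $*$. Let $o\in\mathbb{H}$ be the point at height $1$ above $0$, so that $2\cosh d(o,go)=\|g\|^2$. For $g\in\GG$ the ratios $a/c$, $b/d$, $d/c$, $b/a$ lie in $\DD$. Hence all four entries are nonzero and have absolute value $\asymp\|g\|$. Also $g$ is loxodromic, with attracting fixed point in $\DD$ and repelling fixed point in $-\DD$.

\begin{lemma}\label{enter}
\begin{enumerate}
\item[(a)] Let $R\in M_2(F\otimes\mathbb{R})$ have rank one, with image $\xi$ and kernel $\xi'$. There are $\alpha,\alpha'\in\Gamma$ such that $\alpha\xi$ and $-\alpha'^{-1}\xi'$ are interior to $\DD$. For these, $\alpha g\alpha'\in\GG$ whenever $g\in\Gamma$ is projectively close enough to $R$.
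\item[(b)] There is a finite $\Phi\subset\Gamma$ such that $\Phi g\Phi$ meets $\GG$ for all $g\in\Gamma$ of large norm.
\item[(c)] For every finite $A\subset\Gamma$ there are $\alpha,\alpha'\in\Gamma$ with $\alpha A\alpha'\subset\GG$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the nonzero matrices $g$ for which $g$ and $g^*$ are defined on all of $\HP$ and map it into the interior of $\DD$. Since $\HP$ is compact, they form an open set $\mathcal U$ in projective space. If $R$ has image $\xi$ and kernel $\xi'$, then $R^*$ has image $-\xi'$ and kernel $-\xi$. So $R\in\mathcal U$ when $\xi$ and $-\xi'$ are interior to $\DD$. Every $\Gamma$-orbit in $\partial\mathbb{H}$ is dense, which gives (a).

Elements of large norm are projectively close to the compact set of rank one matrices, so (b) follows from (a).

For (c), take $\beta=\mat2312$ and $\beta'=\mat3423$, whose fixed points are $\pm\sqrt3$ and $\pm\sqrt2$. For $x\in\Gamma$ we have $x(\sqrt2)\ne-\sqrt3$, because $F(\sqrt2)\neq F(\sqrt3)$. Hence $\beta^mx\beta'^m$ tends projectively to the rank one matrix with image $\sqrt3$ and kernel $-\sqrt2$, which is in $\mathcal U$.
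\end{proof}

\subsection{The Geodesic of a Word}\

Give $\XX$ the distance induced by the Sasaki metric. For a bounded Lipschitz function $f$ on $\XX$, let $I_f(g)$ be the integral of $f$ along the directed segment $[o,go]$. In particular $I_1(g)=d(o,go)$. Two segments whose endpoints are a bounded distance apart approach each other exponentially fast away from their ends. So moving the endpoints of a segment by a bounded amount changes the integral of $f$ by $O_f(1)$. Since $\sigma o=o$, we also have
\begin{equation}\label{mirror}
I_f(g^*)=I_{f\circ\iota}(g).
\end{equation}
Write $\ell(\gamma)$ for the translation length of $\gamma$.

\begin{lemma}\label{shadow}
Let $\gamma=g_1\cdots g_k$ with all $g_j\in\GG$. Then $\ell(\gamma)\mu_\gamma(f)$ and $I_f(\gamma)$ are both equal to
$$
I_f(g_1)+\dots+I_f(g_k)+O_f(k).
$$
In $\Gamma\backslash\mathbb{H}$, the closed geodesic and the segment $[o,\gamma o]$ stay within distance $O(1)$ of the union of the segments $[o,g_jo]$. For $X\ge1$, any one closed geodesic comes from $O(X^2)$ elements $\gamma\in\GG$ with $\ell(\gamma)\le X$.
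\end{lemma}
\begin{proof}
A geodesic from $-\DD$ to $\DD$ crosses the hyperplane $\Pi=\{\operatorname{Re}z=0\}$ within an absolute distance $C$ of $o$. Every cyclic rotation of $g_1\cdots g_k$ is in $\GG$. Therefore the axis of $\gamma$ crosses $g_1\cdots g_j\Pi$ at a point $x_j$ within $C$ of $g_1\cdots g_jo$. These hyperplanes are nested, so the points $x_0,\dots,x_k=\gamma x_0$ occur in order. Compare $[x_{j-1},x_j]$ with the translate of $[o,g_jo]$ by $g_1\cdots g_{j-1}$, and $[x_0,x_k]$ with $[o,\gamma o]$. This gives the first two claims.

For the last, fix a lift of the closed geodesic and a segment of length $X$ on it. This segment covers a period. If $\gamma$ is one of the elements being counted, some $g\in\Gamma$ takes its axis to the lift and its point $x_0$ into the segment. Then $go$ and $g\gamma o$ lie within $C$ of a fixed segment of length $2X$. This leaves $O(X)$ choices for each of $g$ and $g\gamma$.
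\end{proof}

\section{Counting Typical Segments}

\begin{proposition}\label{alphabet}
Let $\mu$ be an invariant probability measure of entropy $h$, let $\mathcal F$ be a finite set of bounded Lipschitz functions, and let $\varepsilon>0$. For arbitrarily large $L$ there is a nonempty finite set $S\subset\GG$ such that
\begin{enumerate}
\item $|I_f(s)-L\mu(f)|\le\varepsilon L$ for all $s\in S$ and $f\in\mathcal F$;
\item $|S|\ge e^{(h-\varepsilon)L}$;
\item the discs $s\HP$, $s\in S$, are pairwise disjoint, and so are the discs $s^*\HP$.
\end{enumerate}
If $\mu$ is supported in a compact set $\mathcal Y$, the segments $[o,so]$ project into a compact set depending only on $\mathcal Y$.
\end{proposition}
\begin{proof}
Suppose first that $\mu$ is ergodic. We construct $S$ for every large $L$.

\emph{Separated orbits.} Given $p>0$, there is $r>0$ such that, for large $L$, every set of measure at least $p$ contains $\gg e^{(h-3\varepsilon/4)L}$ points no two of which stay $r$-close during the time $[0,L]$. This is one half of Katok's entropy formula \cite[Theorem 1.1]{katok}. We recall the argument, as $\XX$ is not compact.

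Choose $\tau>0$ for which the time-$\tau$ map is ergodic, and a finite partition having entropy greater than $\tau(h-\varepsilon/3)$ for that map. Inside its atoms choose compact sets of total measure greater than $1-\beta$, and let $r$ be smaller than their mutual distances. Put $M=\lfloor L/\tau\rfloor$. By the theorems of Shannon--McMillan--Breiman and Birkhoff, all points outside a set of measure $p/2$ have two properties. Their name of length $M$ has measure at most $e^{-(h-\varepsilon/2)L}$, and at most $2\beta M$ of their first $M$ iterates miss the compact sets. Two such points which stay $r$-close have names differing in at most $4\beta M$ places. For small $\beta$, at most $e^{\varepsilon L/4}$ names are that close to a given one. So a maximal separated set of such points has the required size.

\emph{Group elements.} Choose a ball $K\subset\mathbb{H}$ about $o$ such that the vectors based in $K$ project to a set $\XX_K$ of measure greater than $0.9$. In the compactly supported case, take a ball determined by $\mathcal Y$ with $\XX_K\supset\mathcal Y$. For large $L$, a set of measure at least $1/2$ consists of points which lie in $\XX_K$ at times $0$ and $L$, and for which the average of each $f\in\mathcal F$ over $[0,L]$ is within $\varepsilon/2$ of $\mu(f)$. Take a separated subset as above.

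Lift each of these orbit segments so that it begins in $K$. It ends in $gK$ for some $g\in\Gamma$. Segments with very close endpoints stay close throughout, so each $g$ occurs $O_{K,r}(1)$ times. Replace $g$ by an element $s\in\Phi g\Phi\cap\GG$, using Lemma~\ref{enter}(b). A translate of $[o,so]$ has its endpoints within $O_K(1)$ of those of the orbit segment. We now have $\gg e^{(h-3\varepsilon/4)L}$ elements $s\in\GG$ which satisfy (1) and the claim about compact sets, and whose entries are $\asymp e^{L/2}$ in absolute value.

\emph{Disjointness.} For $s=\mat abcd$ and $z\in\HP$,
$$
|s(z)-a/c|=|c|^{-2}|z+d/c|^{-1}\le2|c|^{-2}.
$$
Distinct fractions $a/c$ and $a'/c'$ differ by at least $1/|cc'|$. Each fraction comes from $O(1)$ elements of $\GG$: it determines the first column up to a unit, and then $d/c\in\DD$ is determined modulo $\OO$. So each disc $s\HP$ meets boundedly many of the others. The same holds for the discs $s^*\HP$. A greedy choice keeps a positive proportion of the elements and achieves (3). For large $L$ we get (2) as well.

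\emph{General measures.} The entropy and the numbers $\mu(f)$ are averages over the ergodic decomposition. By the law of large numbers there are ergodic components $\mu_1,\dots,\mu_m$ whose average reproduces all of them to within $\varepsilon/3$. In the compactly supported case we may take the $\mu_j$ supported in $\mathcal Y$. Construct $S_j$ for $\mu_j$, with tolerance $\varepsilon/3$ and a common large length $L'$. Put $S=S_1\cdots S_m$ and $L=mL'$. Property (3) passes to products, by looking at the first or the last factor where two products differ. In particular $|S|=\prod|S_j|$. The remaining claims follow from Lemma~\ref{shadow}.
\end{proof}

\section{Construction of the Sifting Set}\label{sifting}

Fix a finite generating set $A_0$ of $\Gamma$ containing the identity. By Lemma~\ref{enter}(c), fix $\alpha_0,\alpha_0'$ with $S_0=\alpha_0A_0\alpha_0'\subset\GG$. These choices depend only on $F$.

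Let $\mathcal F$ consist of the constant $1$ and finitely many compactly supported Lipschitz functions bounded by $1$, and let it be closed under $f\mapsto f\circ\iota$. Such test functions define the weak-$*$ topology on measures of mass at most $1$. Given $\mu$ and a small $\varepsilon$, take $S$ from Proposition~\ref{alphabet}, with $L$ large in terms of $\mathcal F$ and $\varepsilon$. Our sifting set is the random word
$$
W=W_k=x_1s_1\,x_2s_2\cdots x_ks_k,
$$
where the $x_j\in S_0$ and $s_j\in S$ are independent and uniform. We call each $x_js_j$ a \emph{letter}. From now on $k\to\infty$, and implied constants may depend on $S$, except in terms written $O(\varepsilon)$. The symbol $\epsilon$, as distinct from $\varepsilon$, denotes an arbitrarily small exponent.

\subsection{Size and Distribution}\

By Lemma~\ref{shadow}, every value of $W$ satisfies
\begin{equation}\label{typical}
|I_f(W)-kL\mu(f)|\le2\varepsilon kL\qquad(f\in\mathcal F).
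\end{equation}
Define $B$, $T$ and $\delta$ by
$$
B=e^{n(1+3\varepsilon)L/2},\qquad T=B^k,\qquad |S|=B^{2\delta}.
$$
The entries of $W$ are nonzero and have norm at most $T$, and
\begin{equation}\label{delta}
\delta\ge\frac{h(\mu)-\varepsilon}{n(1+3\varepsilon)}.
\end{equation}
Once the $x_j$ are fixed, different sequences $(s_j)$ give disjoint discs $W\HP$ and disjoint discs $W^*\HP$. So for every point $\xi$ and every $k$,
\begin{equation}\label{atom}
\Prob(\xi\in W_k\HP)\le B^{-2\delta k},\qquad \Prob(\xi\in W_k^*\HP)\le B^{-2\delta k}.
\end{equation}

\subsection{Expansion}\

We use property $(\tau)$ for congruence subgroups. There is $\kappa_0>0$ such that, whenever $\Gamma$ acts on a finite set $\Omega$ through some $\SL(\OO/\mfq)$ and $\varphi\in\ell^2(\Omega)$ is orthogonal to the invariant functions, some $x\in A_0$ has $\|x\varphi-\varphi\|\ge\kappa_0\|\varphi\|$. This follows from Selberg's theorem \cite{selberg} and its analogue over imaginary quadratic fields \cite{sarnak}; see \cite[Chapter 4]{lubotzky}.

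Since $A_0$ contains the identity, averaging over $A_0$ shrinks every such $\varphi$ by a factor $\lambda<1$ depending only on $F$. Let $\mathcal M$ be the operator on $\ell^2(\Omega)$ which averages over one random letter. It is the average over $A_0$ composed with contractions that preserve orthogonality to the invariants. Hence
\begin{equation}\label{gap}
\|\mathcal M^j\varphi\|\le\lambda^j\|\varphi\|\qquad\text{for $\varphi$ orthogonal to the invariant functions.}
\end{equation}

\section{Small Divisors}

We detect square factors of $\Delta(g)=\tr^2g-4$ by counting fixed points. For an odd prime $\mfp$, let $\phi_\mfp(g)$ be the number of fixed points of $g$ on $\Omega_\mfp=\PP(\OO/\mfp)\sqcup\PP(\OO/\mfp^2)$.

\begin{lemma}\label{fixed}
With $P=\N\mfp$ we have
$$
P\,\ind{\mfp^2\mid\Delta(g)}\le\phi_\mfp(g)\ll1+P\,\ind{\mfp^2\mid\Delta(g)}+P^2\,\ind{g\equiv\pm I\ (\mfp^2)}.
$$
The mean of $\phi_\mfp^2$ over $\SL(\OO/\mfp^2)$, which is the number of orbits on $\Omega_\mfp\times\Omega_\mfp$, is at most $16$.
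\end{lemma}
\begin{proof}
The fixed points are the zeros of $Q=cx^2+(d-a)xy-by^2$, a form of discriminant $\Delta(g)$. Suppose that $Q\not\equiv0\pmod\mfp$. Completing the square shows that $\phi_\mfp=1+P$ if $\mfp^2\mid\Delta(g)$, and that $\phi_\mfp\le4$ otherwise. If $Q$ vanishes modulo $\mfp$ but not modulo $\mfp^2$, then $\mfp^2\mid\Delta(g)$ and $P+1\le\phi_\mfp\le3P+1$. If $Q$ vanishes modulo $\mfp^2$, then $g\equiv\pm I$ and every point is fixed. Finally, the stabilizer of a point of $\PP(\OO/\mfp^2)$ has four orbits on that set, which gives the last claim.
\end{proof}

\begin{proposition}\label{small}
There are $p_0>0$, depending only on $F$, and $c_1>0$, depending only on $F$ and $B$, such that the following holds for large $k$ and all $g_0\in\Gamma$. Each of the events
\begin{itemize}
\item $g_0W$ is admissible at all primes of norm at most $T^{c_1}$,
\item $\mfp^2\nmid\Delta(g_0W)$ for all primes of norm at most $T^{c_1}$,
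\end{itemize}
has probability at least $p_0$.
\end{proposition}
\begin{proof}
By \eqref{gap}, the probability that $g_0W$ lies in a given subset of $\SL(\OO/\mfq)$ is the density of that subset plus $O(\lambda^k(\N\mfq)^{3/2})$.

Each condition at $\mfp$ fails on a proportion $O((\N\mfp)^{-2})$ of $\SL(\OO/\mfp^2)$. For odd $\mfp$, the proportion is at most $4/\psi(\mfp^2)$ in the first case, and Lemma~\ref{fixed} covers the second. Neither condition fails identically. Indeed $\mat11\varpi{1+\varpi}$ is admissible at $\mfp$, and a matrix of trace $0$ (for odd $\mfp$) or $1$ (for $\mfp\mid2$) has $\mfp\nmid\Delta$. So in both cases the product over all $\mfp$ of the local densities is at least some $2p_0>0$.

For fixed $Z$, the conditions at all primes of norm at most $Z$ therefore hold with probability at least $2p_0-o(1)$. The primes with $Z<\N\mfp\le T^{c_1}$ remove $O(1/Z+\lambda^kT^{4c_1})$. Take $Z$ large, and $c_1$ so small that $\lambda B^{4c_1}<1$.
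\end{proof}

We say that $z\in\OO$ has a \emph{large square factor} if $\mfp^2\mid z$ for some prime with $\N\mfp>T^{c_1}$.

\section{Large Divisors}

\subsection{A Level of Distribution}\

For an odd prime $\mfr$ let $\chi_\mfr$ be the quadratic character of $\OO/\mfr$. For distinct odd primes put $\chi_{\mfr\mfr'}=\chi_\mfr\chi_{\mfr'}$.

\begin{proposition}\label{level}
Let $0<\omega<\delta$. There is $c_2>0$ with the following property. Let $g_0\in\GG\cup\{I\}$ have entries of norm at most $T^{10}$, let $z$ be one of the four entries of $g_0W$, and let $\mathcal Q$ be any set of at most $T^\omega$ nonzero ideals. Then
\begin{equation}\label{plain}
\sum_{\mfq\in\mathcal Q}\Big|\Prob(\mfq\mid z)-\frac1{\psi(\mfq)}\Big|\ll T^{-c_2}.
\end{equation}
If $\mathfrak n$ is a product of two distinct odd primes, then
\begin{equation}\label{twisted}
\sum_{\mfq\in\mathcal Q}\big|\E[\ind{\mfq\mid z}\chi_{\mathfrak n}(z)]\big|\ll T^{-c_2}\,\N\mathfrak n.
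\end{equation}
\end{proposition}
\begin{proof}
Put $k_1=\lceil\omega k/(2\delta)\rceil$ and $j=k-2k_1$, so that $j\gg k$. Split $W=W'W''W'''$ into words of $k_1$, $j$ and $k_1$ letters. Then $z=vW''u$, where $v$ is a row of $g_0W'$ and $u$ is a column of $W'''$.

The point $u_1/u_2$ lies in $W'''\HP$, and the point $v_2/v_1$ lies in $W'^*g_0^*\HP\subset W'^*\HP$. By \eqref{atom}, two independent copies of $u$, or of $v$, are proportional with probability at most $T^{-\omega}$. If they are not proportional, their determinant is nonzero and has $O(T^\epsilon)$ divisors. Let $C_\mfq(u)$ be the probability that two independent copies of $u$ agree in $\PP(\OO/\mfq)$, and define $C_\mfq(v)$ likewise. We have shown that
\begin{equation}\label{collision}
\sum_{\mfq\in\mathcal Q}C_\mfq(u)\ll T^\epsilon,\qquad \sum_{\mfq\in\mathcal Q}C_\mfq(v)\ll T^\epsilon.
\end{equation}

On $\Omega=\PP(\OO/\mfq)$, let $\varphi$ be the law of $u$ and $\varphi'$ the law of $\ker v$. Then $\Prob(\mfq\mid z)=\langle\mathcal M^j\varphi,\varphi'\rangle$, while $\|\varphi\|^2=C_\mfq(u)$ and $\|\varphi'\|^2=C_\mfq(v)$. The action is transitive, so \eqref{gap} gives
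$$
\Big|\Prob(\mfq\mid z)-\frac1{\psi(\mfq)}\Big|\le\lambda^j\sqrt{C_\mfq(u)C_\mfq(v)}.
$$
By Cauchy--Schwarz and \eqref{collision}, the sum over $\mathcal Q$ is $O(\lambda^jT^\epsilon)$. This proves \eqref{plain}.

In \eqref{twisted}, the terms with $\mfq$ not coprime to $\mathfrak n$ vanish. For the others, use the transitive action on
$$
\Omega=\PP(\OO/\mfq)\times\{\text{unimodular columns modulo }\mathfrak n\}.
$$
Let $\varphi$ be the law of $u$ on $\Omega$, so that $\|\varphi\|^2\le C_\mfq(u)$, and put
$$
\varphi'(\xi,y)=\E[\ind{\ker v=\xi}\chi_{\mathfrak n}(vy)].
$$
Then $\|\varphi'\|^2\le(\N\mathfrak n)^2C_\mfq(v)$. Multiplying $y$ by a scalar at which $\chi_{\mathfrak n}=-1$ shows that $\varphi'$ has sum zero. The expectation in \eqref{twisted} is $\langle\mathcal M^j\varphi,\varphi'\rangle$, and we conclude as before.
\end{proof}

\subsection{The Square Sieve}\

Say that a nonzero $z\in\OO$ has \emph{type $\mfm$} if $(z)=\mfm\mathfrak b^2$ for an integral ideal $\mathfrak b$. The ratio of two elements of type $\mfm$ generates the square of a fractional ideal. Since the class group and the unit group are finite, the elements of type $\mfm$ lie in $O(1)$ cosets of $F^{\times2}$.

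Let $\mathcal C$ be such a coset. For each odd prime $\mfr$, the character $\chi_\mfr$ takes a single value $e_\mfr=\pm1$ on the integers in $\mathcal C$ which are prime to $\mfr$. If $\mathcal R$ is a finite set of odd primes, at most half of which divide $z$, then
\begin{equation}\label{square}
\ind{z\in\mathcal C}\le\frac4{|\mathcal R|^2}\Big(\sum_{\mfr\in\mathcal R}e_\mfr\chi_\mfr(z)\Big)^2.
\end{equation}
We will always take $\gg R/\log R$ primes with norms in $(R,2R]$, and $0<\N z\le R^{O(1)}$. The hypothesis on $z$ then holds for large $R$.

\subsection{Linear Forms on a Box}\

The next lemma is used only for Theorem~\ref{any}.

\begin{lemma}\label{box}
Fix $\kappa>0$ and $r\in\{1,2\}$. Let $U$ be large, let $Y\le U$ satisfy $Y^r\ge U^{1/3+\kappa}$, and let $\mathcal B$ be the set of $y\in\OO^r$ whose coordinates have norm at most $Y$. Let $z(y)=z_0+x\cdot y$ have coefficients in $\OO$ of norm at most $U$, and suppose that $x\cdot y\ne0$ for all nonzero $y\in\mathcal B$. Then
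$$
\#\{y\in\mathcal B: z(y)\text{ has type $\mfm$ for some $\mfm$ with }\N\mfm\le U^{1/3}\}\ll_\kappa Y^rU^{-\kappa/20}.
$$
\end{lemma}
\begin{proof}
Fix $\mfm$. By the pigeonhole principle there is a nonzero $y_0\in\OO^r$ with $\mfm\mid x\cdot y_0$ and with coordinates of norm $O(U^{1/(3r)})$. Then $y_0\in\mathcal B$, so $x\cdot y_0\ne0$. With $H=\lfloor U^{\kappa/4}\rfloor$, the coordinates of $Hy_0$ have norm $O(Y)$.

The set $\{y:\mfm\mid z(y)\}$ is invariant under translation by $y_0$. Partition it into progressions of length $H$ and difference $y_0$, and keep those which meet $\mathcal B$. They lie in a box $\mathcal B'$, independent of $\mfm$, with $O(Y^r)$ points.

On each progression apply \eqref{square} with $R=H^{1/3}$. For $\mathcal R$ take primes of degree one, lying over distinct rational primes and not dividing $x\cdot y_0$. For $\mfr\neq\mfr'$, the sum of $\chi_{\mfr\mfr'}(z(y))$ over $\N(\mfr\mfr')$ consecutive terms vanishes. So the number of terms of type $\mfm$ is
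$$
\ll H/|\mathcal R|+R^2\ll H^{3/4}.
$$
At most one term of a progression has $z(y)=0$. Thus the number of $y\in\mathcal B$ with $z(y)$ of type $\mfm$ is
$$
\ll H^{-1/4}\,\#\{y\in\mathcal B': z(y)\ne0,\ \mfm\mid z(y)\}.
$$
By the divisor bound, the sum over $\mfm$ is $O(H^{-1/4}Y^rU^\epsilon)$.
\end{proof}

\section{Sieve Theorems}

\subsection{Entries}\

\begin{theorem}\label{entries}
If $\delta>1/3$, then $W$ is admissible with probability at least $p_0-o(1)$.
\end{theorem}
\begin{proof}
By Proposition~\ref{small}, it suffices to show that an entry $z$ has a large square factor with probability $o(1)$. Apply Proposition~\ref{level} with $1/3<\omega<\delta$. By \eqref{plain}, the primes with $T^{c_1}<\N\mfp\le T^{1/3}$ contribute $O(T^{-c_1}+T^{-c_2})$.

If $\mfp^2\mid z$ with $\N\mfp>T^{1/3}$, then $z$ has type $\mfm$ with $\N\mfm\le T^{1/3}$. Let $\mathcal R$ be the set of primes with norm in $(R,2R]$, where $R=T^{c_2/3}$. Multiply \eqref{square} by $\ind{\mfm\mid z}$, take expectations, and sum over $\mfm$ and its cosets $\mathcal C$. The probability in question is
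$$
\ll\frac1{|\mathcal R|}\sum_{\N\mfm\le T^{1/3}}\Prob(\mfm\mid z)+\max_{\mfr\ne\mfr'}\sum_{\N\mfm\le T^{1/3}}\big|\E[\ind{\mfm\mid z}\chi_{\mfr\mfr'}(z)]\big|.
$$
By the divisor bound and \eqref{twisted}, this is $O(T^\epsilon/R+R^2T^{-c_2})=o(1)$.
\end{proof}

\subsection{Traces}\

\begin{theorem}\label{traces}
If $\delta>6/7$, then $\Delta(W)$ is square-free with probability at least $p_0-o(1)$.
\end{theorem}
\begin{proof}
Again only large square factors remain. We write $P=\N\mfp$.

\emph{Primes with $P>T^{2/7}$.} Here $\mfp^2$ divides one of the nonzero numbers $\tr W\pm2$. This leaves $\ll\sum_\mfp T/P^2\ll T^{5/7}$ possible traces. Each trace belongs to $O(T^{1+\epsilon})$ possible matrices $W$: choose $a$, and then factor $bc=ad-1\neq0$. By \eqref{atom}, each matrix has probability at most $T^{-2\delta}$. The total is $O(T^{12/7-2\delta+\epsilon})=o(1)$.

\emph{Primes with $T^{c_1}<P\le T^{2/7}$.} Put $k_1=\lceil3k/(7\delta)\rceil$ and $j=k-2k_1\gg k$, so that $B^{-2\delta k_1}\le T^{-6/7}$. The representation on $\ell^2(\Omega_\mfp\times\Omega_\mfp)$ has character $\phi_\mfp^2$. Separating the invariant functions and using \eqref{gap}, we get
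$$
\E\,\phi_\mfp(W)^2=\tr\mathcal M^k\le16+\lambda^j\|\mathcal M^{k_1}\|_{\mathrm{HS}}^2=16+\lambda^j\,\E\,\phi_\mfp(V)^2.
$$
Here $V=W'^{-1}W''$, where $W'$ and $W''$ are independent words of $k_1$ letters. By Lemma~\ref{fixed},
\begin{equation}\label{three}
\Prob(\mfp^2\mid\Delta(W))\ll P^{-2}+\lambda^j\,\Prob(\mfp^2\mid\Delta(V))+\lambda^jP^2\,\Prob(V\equiv\pm I\ (\mfp^2)).
\end{equation}

For the last term, let $m\le k_1$ be maximal with $4B^m<P^2$. A product of $m$ letters is determined by its residue modulo $\mfp^2$. Condition on $W'$ and on all but the last $m$ letters of $W''$. Then \eqref{atom} gives
$$
\Prob(V\equiv\pm I\ (\mfp^2))\le2B^{-2\delta m}\ll P^{-4\delta}+T^{-6/7}.
$$
After multiplication by $P^2$, the sum over $P\le T^{2/7}$ is $O(1)$.

For the middle term, a nonzero $\Delta(V)$ has $O(k)$ prime factors, so
$$
\sum_{\N\mfp\le T^{2/7}}\Prob(\mfp^2\mid\Delta(V))\ll k+T^{2/7}\,\Prob(\tr V=\pm2).
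$$
Fix $W'=\mat abcd$ and write $W''=\mat xyzw$. If $\tr V=dx-cy-bz+aw=\pm2$, the two determinant conditions give
$$
(ay-bx)(az-cx)=-(x\mp a)^2.
$$
Let $T_1=B^{k_1}\le T^{1/2}$. Each $x\ne\pm a$ leaves $O(T^\epsilon)$ choices of $(y,z)$. If $x=\pm a$, then $y$ or $z$ is determined, which leaves $O(T_1)$ choices. In all cases $w$ is determined by $x,y,z$. So $\Prob(\tr V=\pm2)\ll T^{1/2+\epsilon-6/7}\ll T^{-2/7}$.

Altogether, the sum of \eqref{three} over our range of primes is $O(T^{-c_1}+k\lambda^j)=o(1)$.
\end{proof}

\section{Final Estimates}

\subsection{Measures of Large Entropy}\

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that the inequality is strict. By \eqref{delta}, for small $\varepsilon$ we have $\delta>1/3$ in case (i) and $\delta>6/7$ in case (ii). Put $\gamma=WW^*$ in case (i) and $\gamma=W$ in case (ii). By Theorems~\ref{entries} and~\ref{traces} and Lemma~\ref{criterion}, $\gamma$ is fundamental with probability at least $p_0/2$.

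Lemma~\ref{shadow}, together with \eqref{mirror} and \eqref{typical}, gives $\mu_\gamma(f)=\mu(f)+O(\varepsilon)$ for $f\in\mathcal F$. In case (i) this uses the symmetry of $\mu$. So $\mu_\gamma\in\mathcal V$ for suitable $\mathcal F$ and all small $\varepsilon$. The length $\ell(\gamma)$ is $2kL(1+O(\varepsilon))$ in case (i) and $kL(1+O(\varepsilon))$ in case (ii).

Since $\gamma(\infty)\in W\HP$, each value of $\gamma$ has probability at most $|S|^{-k}$ by \eqref{atom}. By the last part of Lemma~\ref{shadow}, we obtain
$$
\gg k^{-2}e^{(h(\mu)-\varepsilon)kL}
$$
distinct fundamental geodesics. This holds for all large $k$, and $\varepsilon$ is arbitrary, so the stated counts follow.

If $\mu$ has compact support, the segments $[o,so]$ and $[o,s^*o]$, for $s\in S\cup S_0$, project into a compact set which does not depend on $\mathcal F$ or $\varepsilon$. By Lemma~\ref{shadow}, our geodesics stay within a bounded distance of it.

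In the case of equality, apply what we have proved to $(1-\theta)\mu+\theta m_\XX$ and let $\theta\to0$.
\end{proof}

\subsection{Arbitrary Measures}\

The constant $2/3$ in Theorem~\ref{any}(a) corresponds to Prachar's bound $q^{3/2+\epsilon}$ for the least square-free number in a reduced class modulo $q$ \cite{prachar}.

\begin{proof}[Proof of Theorem~\ref{any}(a)]
We may assume that $0<\rho<2/3$. Take a single element $g\in S$ from Proposition~\ref{alphabet}. In this proof $L\to\infty$, and the constants do not depend on $L$. We attach two cusp excursions to $g$.

For $j,l\in\OO$ let
$$
u(j)=\mat1j01,\qquad E=\mat0{-1}10,\qquad M=u(j)Eu(l)=\mat j{jl-1}1l.
$$
As $|j|,|l|\to\infty$, the matrix $M$ tends projectively to $\mat0100$. Take $\alpha,\alpha'$ for this limit from Lemma~\ref{enter}(a). Then $\alpha M\alpha'\in\GG$ once $|j|$ and $|l|$ exceed a constant. Put $\gamma=\alpha M\alpha'g$.

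We have $I_1(M)=2\log|jl|+O(1)$. Up to $O(1)$, this is the length of the broken path from $o$ through $u(j)o$ to $Mo$, so $[o,Mo]$ passes within $O(1)$ of $u(j)o$. The two pieces of the path are translates of $[o,u(j)o]$ and $[o,u(l)o]$, which spend a bounded time below any fixed height. Hence $I_f(\alpha M\alpha')=O_f(1)$ for compactly supported $f$.

Define $J$ by $\frac2n\log J=(\frac1\rho-1)L$. We will take $J/2<\N j\le J$ and $|l|=e^{o(L)}$. Lemma~\ref{shadow} then gives $\mu_\gamma(f)=\rho\mu(f)+O(\varepsilon)$ for the compactly supported $f\in\mathcal F$. It remains to make $\Delta(\gamma)$ square-free.

Write $\alpha'g\alpha=\mat abcd$. Since $\alpha(\infty)$ and $g\alpha(\infty)$ lie in $\DD$ while $\alpha'^{-1}(\infty)\in-\DD$, we have $|c|\asymp\|g\|$. The trace of $\gamma$ is
$$
t_j=t_0+jA,\qquad A=a+lc,\qquad t_0=b+ld-c.
$$
Modulo $A$ we have $ct_j\equiv-1-c^2$, and so $c^2(t_j^2-4)\equiv(c^2-1)^2$. Now $c$ is invertible modulo $c^2-1$, and $c^2-1$ has $e^{o(L)}$ divisors. By inclusion--exclusion we can choose $l$, large but of size $e^{o(L)}$, with $A$ coprime to $c^2-1$. Then $A\neq0$, and $A$ is coprime to every $t_j^2-4$.

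The numbers $A$, $t_0\pm2$ and $t_j\pm2$ have norm at most some $U=e^{n(1/\rho+O(\varepsilon))L/2}$. As $\rho<2/3$, for small $\varepsilon$ we have $J\ge U^{1/3+\kappa}$ with a fixed $\kappa>0$.

If $\mfp\nmid A$, then $t_j$ runs uniformly through the residues modulo $\mfp^2$ as $j$ does. Those with $\mfp^2\mid t^2-4$ form a proper subset, of size two when $\mfp$ is odd. So for any fixed $Z$, the primes of norm at most $Z$ leave $\gg J$ values of $j$, with a constant independent of $Z$. The primes with $Z<\N\mfp\le U^{1/3}$ remove $O(J/Z+U^{1/3})$ values. By Lemma~\ref{box}, applied to $t_j\pm2$ with $r=1$ and $Y=J$, the larger primes remove $o(J)$. So some $t_j^2-4$ is square-free. These discriminants tend to infinity with $L$, so we get infinitely many fundamental geodesics.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{any}(b)]
For $\theta\ge1/2$, Theorem~\ref{main} applies with $\eta=n/3$. Let $1/6<\theta<1/2$ and $\kappa=\theta-1/6$. Construct $W$ from $\mu'$ as in Section~\ref{sifting}. By \eqref{delta}, we can make $\delta$ exceed any given number below $1$ by taking $\eta$ and $\varepsilon$ small.

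Apply Proposition~\ref{alphabet} also to $\mu$, with a large length $L'$, and pick one element $s$ of the resulting set. Put
$$
g_0=s^{\lfloor(1-\theta)kL/(\theta L')\rfloor},\qquad g=g_0W,\qquad\gamma=gg^*.
$$
Then $\mu_\gamma(f)=(1-\theta)\mu(f)+\theta\mu'(f)+O(\varepsilon)$. Compactness and the existence of infinitely many distinct geodesics follow as in Theorem~\ref{main}, once we know that $g$ is admissible with probability bounded below. By Proposition~\ref{small}, it is enough to show that an entry $z$ of $g$ has a large square factor with probability $o(1)$.

Write $z=x\cdot y$, where $x$ is a row of $g_0$ and $y$ is a column of $W$. The coordinates of $x$ have norm $T^{(1-\theta)/\theta+O(\varepsilon)}$, which exceeds $T$. These norms and $\N z$ are at most some $U=T^{1/\theta+O(\varepsilon)}$, and $T^2\ge U^{1/3+\kappa}$ for small $\varepsilon$. By \eqref{atom}, each value of $y_1/y_2\in\DD$ has probability at most $T^{-2\delta}$. There are three ranges of primes.

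The primes with $T^{c_1}<\N\mfp\le T^{1/2}$ contribute $o(1)$, by \eqref{plain} with $\omega=2/3$.

Next let $T^{1/2}<\N\mfp\le U^{1/3}$. Two columns $y$ with $\mfp^2\mid x\cdot y$ have determinant divisible by $\mfp^2$. So the corresponding points of $\DD$ are equal or at least $(\N\mfp/T)^{2/n}$ apart, and there are $O(1+(T/\N\mfp)^2)$ of them. These primes contribute $O(T^{-2\delta}(U^{1/3}+T^{3/2}))$.

For the remaining primes use Lemma~\ref{box} with $r=2$ and $Y=T$. Its hypothesis holds because $x$ is unimodular: the solutions of $x\cdot y=0$ are the multiples of $(-x_2,x_1)$, and the nonzero ones lie outside the box. The contribution is $O(T^{2-2\delta}U^{-\kappa/20})$.

All three contributions are $o(1)$ once $\eta$ and $\varepsilon$ are small in terms of $\theta$.
\end{proof}

\subsection{All Measures under the $abc$ Conjecture}\

For $\xi=(x_1:x_2)\in\PP(F)$ with $x_1,x_2\in\OO$, let $H(\xi)=\max(\N x_1,\N x_2)/\N(x_1\OO+x_2\OO)$. Consider the following statement about a finite set $\Sigma\subset\PP(F)$: for every $\epsilon>0$ and all $\xi\in\PP(F)\setminus\Sigma$,
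\begin{equation}\label{vojta}
\sum_{\mfp:\ \xi\text{ meets }\Sigma\text{ mod }\mfp}\log\N\mfp\ \ge\ (|\Sigma|-2-\epsilon)\log H(\xi)-O_{\Sigma,\epsilon}(1).
\end{equation}
For $\Sigma=\{0,1,\infty\}$ this is the $abc$ conjecture for $F$. By Elkies's argument with Belyi maps, that case implies \eqref{vojta} for every $\Sigma$ \cite{elkies,vF}. We assume it from now on. Using it on many linear forms at once is an idea of Granville \cite{granville}; see \cite[Appendix A]{bazlov} for an application of $abc$ to sparse sets defined by digits.

\begin{lemma}\label{few}
Fix pairwise non-proportional unimodular columns $y_1,\dots,y_m$. Let $x$ be a row over $\OO$ with coordinates of norm $O(T)$ and with all $xy_j\ne0$. Let $\mfg$ be the ideal generated by its coordinates, and put $\mfa_j=(xy_j)\mfg^{-1}$. For large $T$, at most $4/c_1$ of the ideals $\mfa_j$ have a large square factor.
\end{lemma}
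\begin{proof}
The point $\xi=\ker x$ agrees with $y_j$ modulo $\mfp$ exactly when $\mfp\mid\mfa_j$. Also $\N\mfa_j\ll H(\xi)\ll T$. So \eqref{vojta}, with $\epsilon=1$, gives
$$
\sum_j\log\frac{\N\mfa_j}{\N(\operatorname{rad}\mfa_j)}\le3\log H(\xi)+O(1)\le4\log T.
$$
An ideal with a large square factor contributes more than $c_1\log T$ to the left side.
\end{proof}

\begin{lemma}\label{rare}
Let $x$ be a fixed unimodular row and $y$ a fixed unimodular column, and suppose that $xWy$ never vanishes for large $k$. Then $xWy$ has a large square factor with probability $o(1)$.
\end{lemma}
\begin{proof}
Write $W=W'W''$, where $W''$ consists of the last $k_0$ letters and $k_0$ is fixed. Up to units, $W''y$ ranges over a fixed finite set of non-proportional unimodular columns. Given $W'$, Lemma~\ref{few} shows that at most $4/c_1$ of them produce a large square factor. By \eqref{gap}, each has probability at most $1/\psi(\mfq)+\lambda^{k_0}$ for every $\mfq$, and hence at most $\lambda^{k_0}$. So the upper limit of the probability in question is at most $4\lambda^{k_0}/c_1$. Now let $k_0\to\infty$.
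\end{proof}

\begin{proof}[Proof of Theorem~\ref{abc}]
Construct $W$ from $\mu$, with no condition on $\delta$. By Proposition~\ref{small} and Lemma~\ref{rare}, $W$ is admissible with probability at least $p_0-o(1)$.

Suppose that $\mu$ is symmetric with compact support. Then the geodesics of $WW^*$ are low-lying and approximate $\mu$, as in the proof of Theorem~\ref{main}. We must check that they are infinite in number. The matrix $WW^*$ determines the nonzero products $ab$ and $cd$, so it comes from $O(T^\epsilon)$ values of $W$. Each value of $W$ has probability at most $\lambda^k$, by \eqref{gap} with a large modulus. So Lemma~\ref{shadow} gives $\gg\lambda^{-k}T^{-\epsilon}k^{-2}$ fundamental geodesics, and this tends to infinity.

Now let $\mu$ be arbitrary. Fix an integer $J>12/(c_1p_0)$. By Lemma~\ref{enter}(c), choose $\alpha,\alpha'$ with $\alpha u(j)\alpha'\in\GG$ for $j=1,\dots,J$, and put
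$$
\gamma_j=\alpha u(j)\alpha'W.
$$
For large $k$ we have $\mu_{\gamma_j}(f)=\mu(f)+O(\varepsilon)$. The trace of $\gamma_j$ is $t_j=t_0+jA$, where $t_0$ and $A$ are the trace and the lower left entry of $\alpha'W\alpha$. Since $\ell(\gamma_j)\to\infty$, we have $|t_j|\to\infty$. In particular $A\ne0$, because a triangular element of $\Gamma$ has bounded trace. By Lemma~\ref{rare}, with probability $1-o(1)$ the entry $A$ has no large square factor. Suppose that this is so.

Fix a sign, and apply Lemma~\ref{few} to $x=(A,t_0\pm2)$ and $y_j=(j,1)^{\mathsf T}$. Thus $(t_j\pm2)=\mfg\mfa_j$ with $\mfg\mid A$. Suppose that $\mfp^2\mid t_j\pm2$ and $\N\mfp>T^{c_1}$. As $\mfp^2\nmid\mfg$, either $\mfp^2\mid\mfa_j$, or $\mfp$ divides both $\mfg$ and $\mfa_j$. The first happens for at most $4/c_1$ values of $j$. In the second case there are at most $2/c_1$ choices of $\mfp$. Each of them divides at most one $\mfa_j$, because the $y_j$ are distinct in $\PP(\OO/\mfp)$ for large $k$. Counting both signs, $t_j^2-4$ has a large square factor for at most $12/c_1$ values of $j$.

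By Proposition~\ref{small}, the expected number of $j$ for which $t_j^2-4$ is square-free is therefore at least
$$
p_0J-12/c_1-o(1)>0.
$$
So for every large $k$, some $\gamma_j$ is fundamental. The discriminants tend to infinity with $k$, and $\mathcal F$ and $\varepsilon$ were arbitrary. Hence $\mu$ is a fundamental limit.
\end{proof}

\begin{thebibliography}{ELMV09}

\bibitem[Baz26]{bazlov} N. Bazlov. Squarefree polynomials with missing digits. arXiv:2608.17892, 2026.

\bibitem[BK17]{BK2} J. Bourgain and A. Kontorovich. Beyond expansion II: low-lying fundamental geodesics. \emph{J. Eur. Math. Soc.}, 19:1331--1359, 2017.

\bibitem[BK19]{BK3} J. Bourgain and A. Kontorovich. Beyond expansion III: reciprocal geodesics. \emph{Duke Math. J.}, 168:3413--3435, 2019.

\bibitem[BKM19]{BKM} J. Bourgain, A. Kontorovich, and M. Magee. Appendix to M. Magee, H. Oh, and D. Winter, Uniform congruence counting for Schottky semigroups in $\mathrm{SL}_2(\mathbb{Z})$. \emph{J. Reine Angew. Math.}, 753:89--135, 2019.

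\bibitem[CS10]{CS} Y. Coud\`ene and B. Schapira. Generic measures for hyperbolic flows on non-compact spaces. \emph{Israel J. Math.}, 179:157--172, 2010.

\bibitem[Duk88]{duke} W. Duke. Hyperbolic distribution problems and half-integral weight Maass forms. \emph{Invent. Math.}, 92:73--90, 1988.

\bibitem[Elk91]{elkies} N. Elkies. $ABC$ implies Mordell. \emph{Internat. Math. Res. Notices}, (7):99--109, 1991.

\bibitem[ELMV09]{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel, and A. Venkatesh. Distribution of periodic torus orbits on homogeneous spaces. \emph{Duke Math. J.}, 148:119--174, 2009.

\bibitem[Gra98]{granville} A. Granville. $ABC$ allows us to count squarefrees. \emph{Internat. Math. Res. Notices}, (19):991--1009, 1998.

\bibitem[GWW26]{GWW} L. Guan, C. Wu, and W. Wu. Density of periodic measures on $\mathrm{SL}_2(\mathbb{Z})\backslash\mathrm{SL}_2(\mathbb{R})$ with prescribed arithmetic information. arXiv:2611.15685, 2026.

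\bibitem[HB84]{HB} D. R. Heath-Brown. The square sieve and consecutive square-free numbers. \emph{Math. Ann.}, 266:251--259, 1984.

\bibitem[Kat80]{katok} A. Katok. Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES}, 51:137--173, 1980.

\bibitem[Lub94]{lubotzky} A. Lubotzky. \emph{Discrete Groups, Expanding Graphs and Invariant Measures}. Birkh\"auser, 1994.

\bibitem[McK19]{mckeon} K. McKeon. Low-lying geodesics in an arithmetic hyperbolic three-manifold. arXiv:1907.03350, 2019.

\bibitem[Pra58]{prachar} K. Prachar. \"Uber die kleinste quadratfreie Zahl einer arithmetischen Reihe. \emph{Monatsh. Math.}, 62:173--176, 1958.

\bibitem[Sar83]{sarnak} P. Sarnak. The arithmetic and geometry of some hyperbolic three manifolds. \emph{Acta Math.}, 151:253--295, 1983.

\bibitem[Sar07]{sarnakrec} P. Sarnak. Reciprocal geodesics. In \emph{Analytic Number Theory}, Clay Math. Proc. 7, pages 217--237. Amer. Math. Soc., 2007.

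\bibitem[Sel65]{selberg} A. Selberg. On the estimation of Fourier coefficients of modular forms. In \emph{Proc. Sympos. Pure Math.} VIII, pages 1--15. Amer. Math. Soc., 1965.

\bibitem[Sig72]{sigmund} K. Sigmund. On the space of invariant measures for hyperbolic flows. \emph{Amer. J. Math.}, 94:31--37, 1972.

\bibitem[vF02]{vF} M. van Frankenhuysen. The $ABC$ conjecture implies Vojta's height inequality for curves. \emph{J. Number Theory}, 95:289--302, 2002.

\end{thebibliography}
\end{document}
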